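# Rotation distance: no approximation scheme, and a ratio below two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for some $\varepsilon>0$, it is NP-hard to approximate the rotation distance between binary trees within a factor $1+\varepsilon$. We also give the first polynomial-time approximation with ratio bounded below 2. Finally, we show that the filling volume of a triangulated sphere, which Sleator, Tarjan and Thurston used to bound rotation distance, does have an approximation scheme.

## 1. Introduction

Let $d(T,T')$ be the least number of diagonal flips that turn one triangulation of a convex polygon into another. Equivalently, it is the rotation distance between the dual binary trees. Sleator, Tarjan and Thurston [STT] bounded it from below by the number of tetrahedra needed to fill the sphere $T\cup T'$. Write $\operatorname{tetvol}(\sigma)$ for this filling number of a triangulated sphere $\sigma$. On $v\ge13$ vertices both quantities have maximum $2v-10$. This is due to [STT] for large $v$, and in general to Pournin [Po] for flips and to Doyle, Ellison and Wang [DEW1] for fillings.

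The problem of computing $d$ goes back to Culik and Wood [CW]. The best previous results are these.

- Dorfer [Do] proved in 2026 that exact computation is NP-hard. His reduction is from a planar satisfiability problem, and leaves open the possibility of an approximation scheme. Pilz [Pi] had proved hardness of approximation for general planar point sets.
- The best approximation ratio was 2 (Cleary and St. John [CS]), with improvements for restricted inputs [LZ]. Whether 2 can be beaten is stated as open in [Do].

We settle both questions.

**Theorem 1.** *There is $\varepsilon>0$ such that approximating $d(T,T')$ within a factor $1+\varepsilon$ is NP-hard. Hence rotation distance has no polynomial-time approximation scheme unless $\mathrm P=\mathrm{NP}$.*

**Theorem 2.** *A flip sequence of length at most $(2-\frac1{1518})\,d(T,T')$ can be found in polynomial time.*

Filling volume behaves differently.

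**Theorem 3.** *For every fixed $\varepsilon>0$, $\operatorname{tetvol}(\sigma)$ can be approximated within a factor $1+\varepsilon$ in polynomial time.*

We have not optimized the constants, and the exact approximation threshold remains open.

The obstacle to Theorem 1 is that $T\cup T'$ is planar. Separators therefore tend to give approximation schemes, as they do in Theorem 3. We get around this by forcing a bounded number of long chords to appear during the flip sequence. Distant parts of the sphere can then save flips by pairing up, and the pairings can realize a non-planar graph. Section 3 proves a gap theorem for the graphs that we can realize, and Sections 4 and 5 give the reduction. Sections 6 and 7 prove Theorems 2 and 3.

## 2. Conventions

A *chord* is any pair of polygon vertices. A triangulation is a set of chords, and includes the polygon edges. The *apex* of a polygon edge is the third vertex of the triangle on it. The *sides* of a flip are the four sides of its quadrilateral. Thus the apex of an edge changes exactly at the flips having that edge as a side. We use two standard facts.

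**(F1)** [STT] A shortest flip sequence never flips a diagonal common to its two ends. In particular it never reinserts a diagonal. If $T$ has $n\ge1$ diagonals outside $T'$, then $d(T,T')\ge n$. Flipping through fans gives a sequence of at most $2n-1$ flips that keeps all common diagonals.

**(F2)** [Po] Contracting a polygon edge, and collapsing the triangle on it, turns a flip sequence into a flip sequence. Exactly the flips having that edge as a side disappear.

## 3. Vertex cover on ordered graphs

In a graph with linearly ordered vertices, call a matching *simple* if it is of one of two kinds:

- *nested*: its edges $x_iy_i$ satisfy $x_1<\dots<x_t<y_t<\dots<y_1$;
- *consecutive*: each edge joins two consecutive vertices.

Write $\operatorname{vc}(G)$ for the vertex cover number.

**Proposition 4.** *There are constants $J$ and $\gamma>0$ for which the following problem is NP-hard. Given an integer $k_0$ and an ordered $n$-vertex graph $G$ whose edges are partitioned into $J$ simple matchings, distinguish $\operatorname{vc}(G)\le k_0$ from $\operatorname{vc}(G)\ge k_0+\gamma n$.*

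See [BDD] for related hardness results in the broader setting of bounded twin-width. We use three published theorems. Distances between strings are relative Hamming distances.

1. **PCP theorem** [ALMSS]. For some $\gamma_0>0$, it is NP-hard to distinguish satisfiable 3-CNF formulas from those in which every assignment violates at least a $\gamma_0$ fraction of the clauses.
2. **Assignment testers** [Di]. From a Boolean circuit with input $u$, one can compute in polynomial time a list of constraints, each on $O(1)$ bits of $u$ and of an auxiliary string. If $u$ is accepted, some auxiliary string satisfies all of them. For every $u$ and every auxiliary string, the violated fraction is at least $\kappa$ times the distance from $u$ to the accepted inputs. Here $\kappa>0$ is an absolute constant.
3. **Monotone expanders** [BY]. For every large $D$, one can construct in polynomial time $O(1)$ increasing partial maps $\psi$ of $[D]$ such that $|\bigcup_\psi\psi(A)|\ge(1+c_0)|A|$ whenever $|A|\le D/2$. Here $c_0>0$ is an absolute constant.

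*Proof of Proposition 4.* A permutation of an ordered set is *$K$-monotone* if its domain splits into $K$ parts, on each of which it is increasing. Cyclic shifts are 2-monotone. We order products lexicographically. If $\pi$ is $K$-monotone and every $\tau_x$ is $K'$-monotone, then $(x,y)\mapsto(\pi(x),\tau_x(y))$ is $KK'$-monotone.

A *system* consists of an ordered set $\Omega$, an unknown $w$-bit word at each point of $\Omega$, and a list of tests. Each test has $O(1)$ permutations $\pi_1,\pi_2,\dots$ of $\Omega$, each of them $O(1)$-monotone. At a point $x$, the test applies a predicate to one bit of the word at each $\pi_j(x)$. The predicate and the bit addresses may depend on $x$.

A reduction from the PCP theorem has a *gap* if satisfiable formulas give satisfiable systems, while in the other case every assignment fails a constant fraction of the pairs (test, point).

**Step 1: a gap with polylogarithmic $w$.** Let the formula have $n$ variables and clauses indexed by $\mathbb Z_C$. Write $v(c,1),v(c,2),v(c,3)$ for the variables of clause $c$. Put $h=\lceil\log_2n\rceil$, and let $m$ be least with $h^m\ge n$. Give the variables distinct labels $z_v\in\{0,\dots,h-1\}^m$. Set
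$$d=mh,\qquad L=4d,\qquad M=2(m+1)Lh,\qquad N=M^{m+1}=n^{O(1)},$$
and choose a prime $p\in[L,2L]$.

Write elements of $\mathbb Z_N$ with $m+1$ digits in base $M$. Let $s_v$ have digits $(1,z_v)$. Call $y$ *safe* if all its digits are less than $M-Lh$. At least half of all $y$ are safe. For safe $y$ and $0\le t<L$, the sum $y+ts_v$ has no carries.

A truth assignment $\alpha$ extends to a polynomial of degree at most $d$ on $\mathbb F_p^m$. Homogenizing gives a form $P$ of degree $d$ with $P(1,z_v)=\alpha(v)$. Let $g(y)$ be the value of $P$ at the digits of $y$. For safe $y$, the function $t\mapsto g(y+ts_v)$ on $0\le t<L$ is a polynomial of degree at most $d$. Its coefficient of $t^d$ is $\alpha(v)$, independently of $y$.

Encode field elements by Hadamard codewords, of length $O(p)$ and distance $1/2$. The encoded value lists of polynomials of degree at most $d$ on $0\le t<L$ form a code of distance at least $3/8$. Call a codeword true if its coefficient of $t^d$ is 1, and false otherwise. The circuit for clause $c$ accepts the triples of codewords whose truth values satisfy $c$.

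Take $\Omega=\mathbb Z_C\times\mathbb Z_N$. The word at $(c,y)$ has $3L$ slots $(i,t)$, followed by an auxiliary string for the tester of clause $c$. Slot $(i,t)$ is intended to hold the encoding of $g(y+ts_{v(c,i)})$. There are two kinds of tests.

- (i) Check one tester constraint on the word at $(c,y)$. This test accepts automatically when $y$ is unsafe.
- (ii) For a given $j\in\mathbb Z_C$, slot $(i,t)$ and bit position, compare that bit at $(c,y)$ with the same bit of slot $(1,0)$ at $(c+j,\ y+ts_{v(c,i)})$.

There are only eight distinct circuits. By repetition, we may assume that their constraint lists have equal length, and that the two kinds of tests are equally numerous. If $\alpha$ is satisfying, the intended words pass every test.

Conversely, take any words, and fix $c'$ and $y$. For each variable $v$, concatenate the slots $(1,0)$ at the points $(c',y+ts_v)$, $0\le t<L$, into a string $A_v$. Codewords nearest to the $A_v$ define a truth assignment, which violates at least a $\gamma_0$ fraction of the clauses. For a violated clause $c$, the string $A_{v(c,1)}A_{v(c,2)}A_{v(c,3)}$ is at distance at least $\frac13\cdot\frac3{16}=\frac1{16}$ from every accepted input.

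Apply the triangle inequality through the slots of the word at $(c,y)$, and average over $c$, $c'$ and safe $y$. The failure rates of the two kinds of tests then satisfy $\varphi_{\rm i}/\kappa+\varphi_{\rm ii}\ge\gamma_0/32$.

**Step 2: a gap with $w=1$.** Choose a constant $r$ with $\binom hr\ge w$, and use $r$-subsets $S\subseteq[h]$ as bit addresses. Given $F:\Omega\times\mathbb F_2^h\to\mathbb F_2$, each $y\in\mathbb F_2^h$ defines an assignment of the old system by
$$f_y(x)_S=\sum_{Z\subseteq S}F(x,y+\mathbf 1_Z).$$
The new test at $(x,y)$ runs the old test at $x$ on $f_y$. Translation by $\mathbf 1_Z$ is $2^r$-monotone, so this is again a system. Soundness holds separately for each $y$. For completeness, given a satisfying $f$, take $F(x,y)=\sum_Sf(x)_S\prod_{i\in S}y_i$. Then $f_y=f$ for all $y$.

**Step 3: boundedly many maps.** This is expander replacement [PY], made monotone as in [DW]. Number the tests $1,\dots,D$, and write $\Omega$ for the current domain. Take a Boolean variable for each point of $V=[D]\times\Omega$. Run test $i$ on the copy $\{i\}\times\Omega$. For every expander map $\psi$, require the variables $(i,x)$ and $(\psi(i),x)$ to be equal.

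Satisfiability is preserved. In the other case, suppose that $b$ variables disagree with the majority value on their fibre $[D]\times\{x\}$. Then at least $c_0b$ equalities fail, and at least $c_1|V|-O(b)$ test constraints fail, for a constant $c_1>0$. So the number of failures is at least a constant times $|V|$.

Split $V$ according to the monotone pieces of the test permutations. The constraints now fall into $O(1)$ ordered families. Within each family, the variable read in any given position is an increasing function of the constraint.

**Step 4: the graph.** We use a conflict graph as in [FGLSS]. Each variable gets a clique on its two values, and each constraint gets a clique on its satisfying tuples. Join each tuple to the values that it contradicts. In the satisfiable case, an independent set meets every clique. Conversely, an independent set missing $b$ cliques gives an assignment violating $O(b)$ constraints. So the vertex cover number has an additive gap proportional to $|V|$.

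The $O(|V|)$ vertices form $O(1)$ ordered tracks, one for each truth value and one for each pair (family, tuple). The edges form $O(1)$ order-preserving matchings between tracks.

List the tracks one after another. Subdivide every edge twice, which increases the vertex cover number by exactly the number of edges. For each matching in turn, append its pairs of new vertices to the list, in the reverse of the order of its edges. Each matching becomes two nested matchings and one consecutive matching. ∎

## 4. Bands and layered instances

### 4.1 Bands

A *row* is an ordered set of at least three vertices, viewed as a convex polygon. Its *base* is the edge joining its two ends. Two rows $P,Q$ form a convex polygon in which $P$ is traversed forwards and $Q$ backwards.

Choose *terminals* $p_1<\dots<p_m$ in $P$ and $q_1<\dots<q_m$ in $Q$, including the ends of both rows. The *band* is the triangulation in which the edges of $P$ between $p_i$ and $p_{i+1}$ have apex $q_i$, and the edges of $Q$ between $q_{i-1}$ and $q_i$ have apex $p_i$. Its *zigzag* is the sequence $p_1q_1p_2q_2\dots p_mq_m$, and we say that $P$ *leads*. Reversing both orders exchanges the roles of $P$ and $Q$.

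Let $R_P,R_Q$ be triangulations of the rows. A *separation* is a flip sequence from the band to a triangulation containing $R_P\cup R_Q$. Put
$$\lambda=|P|+|Q|+m-5.$$

A *step* deletes $b,c$ from four consecutive terms $a,b,c,d$ of the zigzag, and *records* the chords $ac$ and $bd$. A *reduction* is a sequence of $m-1$ steps.

**Lemma 5.** *If $R_P\cup R_Q$ contains all chords recorded by some reduction, there is a separation of length $\lambda$.*

*Proof.* We maintain the following state.

- The triangles meeting both rows form a strip between a path in $R_P$ and a path in $R_Q$.
- All other triangles belong to $R_P$ or $R_Q$.
- For consecutive terms $a,b,c$ of the current zigzag, the path from $a$ to $c$ is fanned to $b$.

Consider a step $a,b,c,d$. Since $ac$ is a chord of the target, we can shorten the path from $a$ to $c$ to that chord by cutting off ears of the target, one flip each. Do the same for $bd$, and then flip $bc$ to $ad$. This restores the state.

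After the last step, $p_1q_m$ is present and both paths are fanned to its ends. Shorten them to the bases. We have used one flip per triangle of $R_P$ and $R_Q$, and one per step. ∎

Reductions can be obtained from trees. Place the zigzag on a circle, and let $\tau$ be a noncrossing spanning tree on the terminals of one row. Each face of $\tau$ in the disc contains exactly one terminal of the other row. Join that terminal to all vertices of its face. This gives a quadrangulation with one quadrilateral per edge of $\tau$. The other diagonals of these quadrilaterals form the *dual tree* $\tau^*$, a noncrossing spanning tree on the other terminals.

Repeatedly removing a quadrilateral that has three boundary sides other than $q_mp_1$ gives a reduction recording exactly $\tau\cup\tau^*$. The dual of the path $p_1\dots p_m$ is the star at $q_m$.

For the converse, fix a separation of length $\ell$, and call $e=\ell-\lambda+1$ its *excess*. A chord within a row is *lost* if it occurs in the separation but is not in $R_P\cup R_Q$. A flip is *mixed* if it has two vertices in each row. Let $G_P$ be the multigraph on $P$ consisting of the base and the side in $P$ of each mixed flip. Every edge of $G_P$ is in $R_P$ or is lost.

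**Lemma 6.** *The following statements hold, and also with $P$ and $Q$ exchanged.*

*(a) All terminals of $P$ lie in one component of $G_P$.*

*(b) If a terminal other than an end has degree one in $G_P$, then the chord joining its two zigzag neighbours occurs in the separation.*

*(c) Fix a spanning tree $H_P$ of the component in (a). Call its nonterminal vertices* Steiner, *and call the edges of $G_P$ outside $H_P$* surplus. *The Steiner vertices, the surplus edges, and the lost chords of both rows number at most $e$ in total.*

*Proof.* We use a tensor-valued variant of the volume potentials of [DEW1]. Sum $(p'-p)\otimes q\in\mathbb Z^P\otimes\mathbb Z^Q$ over all current triangles $pp'q$ with $p<p'$ in $P$ and $q\in Q$. Only mixed flips change this sum, and a mixed flip on $p,p',q,q'$ changes it by $\pm(p'-p)\otimes(q'-q)$. Comparing the two ends of the separation gives
$$\sum_{\text{mixed flips}}\pm(p'-p)\otimes(q'-q)=\sum_{1<i<m}p_i\otimes(q_{i-1}-q_i)+(\text{terms in }p_1,p_m).$$

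Apply to the first factor the indicator of a component not containing the base. The left side vanishes. The vectors $q_{i-1}-q_i$ are independent, so the component contains no terminal. This proves (a). Taking the coefficient of $p_i$ proves (b).

The number of chords between the rows drops by $|P|+|Q|-4$. So at least that many flips replace such a chord by a chord within a row. The $c$ mixed flips are different from these, and so are the flips that remove lost chords. Therefore
$$\ell\ge|P|+|Q|-4+c+\#\text{lost}.$$
Counting the $c+1$ edges of $G_P$ gives $\#\text{Steiner}+\#\text{surplus}=c+2-m$. This proves (c). ∎

We call lost chords, Steiner vertices and surplus edges *defects*.

### 4.2 Layered instances

A *layered instance* has rows $0,\dots,k$, with $k$ even, and a band between each two consecutive rows. It also has triangulations $C_0,C_k$ of the end rows, called *caps*.

A *solution* consists of a triangulation $R_j$ of every row, and a separation of every band into the chosen triangulations. Its cost is the total length of the separations plus $d(C_0,R_0)+d(C_k,R_k)$. Let $\mathrm{val}$ be the minimum cost.

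**Lemma 7.** *Given a layered instance with $\nu$ vertices, put $M=6\nu$. One can construct in polynomial time triangulations $T,T'$ of a polygon with $O(k\nu)$ vertices such that*
$$\mathrm{val}\le d(T,T')-(k+1)M\le \mathrm{val}+O(k).$$

*Proof.* Place the rows in order around a circle, alternately forwards and backwards. Let row $j$ run from $a_j$ to $b_j$ in the circular order. After $b_k$, place new vertices $x_{k+1},x_k,\dots,x_0$. Call the edge $x_jx_{j+1}$ *gate* $j$.

For $0\le j\le k+1$, let $Z_j$ be the polygon formed by $x_j$ and those of the rows $j-1,j$ that exist. Its *standard* triangulation is the corresponding band or cap, plus one triangle at $x_j$.

In $T$, the odd $Z_j$ are standard, and gate $j$ has apex $a_j$ for even $j$ and $b_j$ for odd $j$. In $T'$, the even $Z_j$ are standard, and gate $j$ has the other end of row $j$ as its apex. All remaining regions are triangles $x_jb_{j-1}a_j$. Finally, subdivide each gate into $M$ edges fanned to its apex, as in the blow-ups of [Do].

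*Upper bound.* Perform the parts of an optimal solution that lie in the odd $Z_j$. With $O(k)$ further flips, create the triangles $x_ja_ib_i$ in each of them. Move the fan of each gate to the other end of its row, using $M$ flips per gate. Then perform the corresponding operations in reverse in the even $Z_j$.

*Lower bound.* Take a shortest sequence. Every edge of a gate is a side of some flip. Call it *direct* if it is a side of exactly one. A direct edge stays direct when another gate edge is contracted, because its apex is always a row vertex.

Contract each gate to a single edge, always choosing a non-direct edge if the gate has one. By (F2), each contraction saves at least one flip. If some gate ends as a non-direct edge, all its contractions saved at least two. By (F1) we have $\mathrm{val}\le4\nu$, so in that case
$$d(T,T')\ge(k+2)(M-1)\ge(k+1)M+\mathrm{val}.$$

Otherwise, in the contracted sequence, each gate changes apex once. The flip that does this has quadrilateral $a_jb_jx_{j+1}x_j$, so the base of row $j$ is present at that moment. Let $R_j$ be the triangulation of the row then.

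At all times the gate triangles divide the polygon into regions, the $j$th contained in $Z_j$. Extend the triangulation of region $j$ to $Z_j$ by adding $R_i$ and the triangle $x_ja_ib_i$ for each row $i$ that is missing from the region. A gate flip changes none of these extended triangulations. Every other flip changes exactly one of them, by a flip.

For odd $j$, the extended triangulation starts standard and ends containing the relevant $R_i$. For even $j$, the same holds with time reversed. Contracting an edge at $x_j$ in each $Z_j$ now gives a solution. Hence
$$d(T,T')\ge(k+1)(M-1)+(k+1)+\mathrm{val}.\qquad∎$$

## 5. Proof of Theorem 1

### 5.1 A string that cannot slide along itself

We need a binary variant of the synchronization strings of Haeupler and Shahrasbi [HS].

**Lemma 8.** *For every $\eta>0$ there is $\delta>0$ such that, for large $N$, one can construct in polynomial time a string $W\in\{0,1\}^N$ with the following property. If $\pi$ is an increasing partial map of $[N]$, defined at $(1-\delta)N$ points or more, and $W_{\pi(i)}=W_i$ wherever it is defined, then $\pi$ has at least $(1-\eta)N$ fixed points.*

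*Proof.* Put $\ell=\lceil(12/\eta)\log_2N\rceil$. Call an increasing partial map *bad* if

- its domain is an interval of length $\ell$ with at most $\beta\ell$ points removed,
- its range misses at most $\beta\ell$ points of the interval it spans, and
- it moves at least $\eta\ell/2$ points.

For small $\beta=\beta(\eta)$, the number of bad maps is at most
$$N^2\Big(\sum_{i\le\beta\ell}\tbinom{2\ell}i\Big)^2\le N^22^{\eta\ell/4},$$
which is polynomial in $N$. The pairs $\{i,\pi(i)\}$ with $\pi(i)\ne i$ form disjoint paths. So a bad map preserves a random $W$ with probability at most $2^{-\eta\ell/2}$. The method of conditional expectations finds a $W$ preserved by no bad map.

Now let $\pi$ be as in the statement, and cut $[N]$ into windows of length $\ell$. At most $2\delta N/(\beta\ell)$ of the restrictions of $\pi$ to full windows fail one of the first two conditions. Each of the others moves fewer than $\eta\ell/2$ points. Thus at most $\delta N+2\delta N/\beta+\eta N/2+\ell$ points are not fixed. This is at most $\eta N$ for small $\delta$ and large $N$. ∎

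### 5.2 The construction

Let $G$ be an $n$-vertex graph from Proposition 4, with $n$ large. We use constants $\eta$ (small), $\mu$ (large) and $L$ (large in terms of $\eta$). Let $W$ be the string of Lemma 8, of length $N=Ln$.

We build a layered instance with $k=6J\mu$. Rows are numbered from top to bottom, and in every band the odd row leads. A vertex is labelled $\mathsf U$ if it is a terminal only for the band above it, $\mathsf D$ if only for the band below, and $\mathsf B$ if for both. References to nonexistent bands are ignored.

For each $f\equiv3\pmod6$, the rows $f-3,\dots,f+3$ form a *stage*. We assign $\mu$ stages to each of the $J$ matchings.

The instance is a left-to-right concatenation of *blocks*. Each block contributes a word, possibly empty, to each row. Two types of blocks meet all rows.

- A *frame* is $\mathsf B$ in every row. The first and last blocks are frames.
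- There is one *wire* for each vertex of $G$, in the given order. It consists of vertices $r\,u\,t\,s=\mathsf{BUDB}$ in odd rows, and $s\,t\,u\,r=\mathsf{BDUB}$ in even rows. We call $t$ the *tip*.

Three further types belong to a single stage and are empty outside it. The *tip* of a letter is marked with a dot.

| row | post | down-letter $\downarrow$ | up-letter $\uparrow$ |
|---|---|---|---|
| $f-3$ | $\mathsf D$ | $\mathsf{DD}$ | $\mathsf{DD}$ |
| $f-2$ | $\mathsf B$ | $\mathsf{BB}$ | $\mathsf{BB}$ |
| $f-1$ | $\mathsf B$ | $\mathsf{BB}$ | $\mathsf{DUDB}$ |
| $f$ | $\mathsf B$ | $\mathsf{DU\dot DUD}$ | $\mathsf{UD\dot UDU}$ |
| $f+1$ | $\mathsf B$ | $\mathsf{UDUB}$ | $\mathsf{BB}$ |
| $f+2$ | $\mathsf B$ | $\mathsf{BB}$ | $\mathsf{BB}$ |
| $f+3$ | $\mathsf U$ | $\mathsf{UU}$ | $\mathsf{UU}$ |

Every block has equally many terminals on the two sides of every band. It therefore occupies an interval of each zigzag.

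Fix a stage. Cut the list of wires into a left side $X$ and a right side $Y$. For a nested matching, cut between $x_t$ and $y_t$. For a consecutive matching, put all wires in $X$. *Ladder order* runs left to right on $X$ and right to left on $Y$, starting at the frames.

The blocks of the stage are arranged in a sequence of *rungs*. Each rung contributes blocks to the two sides, listed here in ladder order.

| rung | on $X$ | on $Y$ |
|---|---|---|
| bit 0 | $\downarrow$ | $\uparrow$, post |
| bit 1 | $\uparrow$ | $\downarrow$, post |
| nested edge $xy$ | $\downarrow,\ x,\ \downarrow$ | $\downarrow,\ y$ |
| consecutive edge $xy$ | $\downarrow,\ x,\ \downarrow,\ y,\ \downarrow$ | nothing |

An unmatched wire forms a rung by itself, on its own side. Order the rungs containing wires so that the wires appear in their given order.

Insert a *segment* of $L$ bit rungs before each unmatched wire. Give each edge rung two segments of its own, one just before it and one just after. There are $n$ segments in all, and we let their bits spell $W$.

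Different stages share the wires and frames. Their other blocks are interleaved arbitrarily, preserving the order within each stage. The instance has $O(kLn)$ vertices. Let $\Lambda$ be the sum of the numbers $\lambda$ over its $k$ bands.

### 5.3 Completeness

**Lemma 9.** $\mathrm{val}\le\Lambda+\operatorname{vc}(G)$.

*Proof.* Let $C$ be a vertex cover. We find reductions of all the bands whose recorded chords do not cross in any row.

**Wires.** In each zigzag a wire reads $r',s,u',t,s',r$, in one direction or the other, where primes mark the lower row.

- If the wire is in $C$, delete $u',t$. This records $st$ and $u's'$.
- Otherwise delete $s,u'$ and then $t,s'$. This records $r'u'$, $st$, $r's'$ and $tr$.

In each row these chords are noncrossing and lie in the wire's quadrilateral. Discard $u$ and $t$ in every row, and also $s$ if the wire is not in $C$. A wire now survives as one $\mathsf B$ in every row, or two if it is in $C$. No chord between surviving vertices crosses a recorded chord.

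It remains to choose a dual pair of trees on the surviving terminals of each band, so that the two trees in each row do not cross. We work one stage at a time.

**Row $f$.** Join the $\mathsf B$'s of $Y$ into a path in ladder order. Join each $\mathsf B$ of a wire in $X$ to the last $\mathsf B$ of $Y$ preceding its rung, and join the two frames. Call the resulting tree the *skeleton*. Assign each letter to a skeleton edge as follows.

- Both letters of a bit rung take the path edge ending at its post.
- In a nested edge rung, the letter on $Y$ takes the path edge entering $y$. If $x\in C$, the letters on $X$ take the two edges at $x$, in order. Otherwise $y\in C$, and they take the edge at $x$ and the edge between the two $\mathsf B$'s of $y$, in that order.
- A consecutive edge rung has at least three surviving $\mathsf B$'s. The outer letters take the edges at the first and last of these. The middle letter takes the edge at an adjacent $\mathsf B$ that is neither first nor last.

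No edge receives two letters of the same kind. Join the tip of each letter to both ends of its edge. Join the two vertices on one side of the tip to the end on that side, and the other two vertices to the other end. Since the assignments follow ladder order, these chords and the skeleton are noncrossing.

The tree for the band below consists of all new chords at $\mathsf D$'s, together with the skeleton edges that received no down-letter. It is a subdivision of the skeleton with leaves attached, and it spans the terminals. The tree for the band above is defined symmetrically.

**Rows $f\pm1$.** By symmetry we consider only row $f+1$. Its upper tree is the dual of the tree just constructed. Its only vertices other than $\mathsf B$'s are the triples $q\,z\,q'=\mathsf{UDU}$ of the down-letters. Each triple lies between two $\mathsf B$'s, say $y_1$ and $y_2$.

In row $f$, the tip of this letter has degree two and its two outer $\mathsf D$'s are leaves. So the dual edges at $q$ and $q'$ are exactly $y_1q$, $qy$, $yq'$ and $q'y_2$, where $y$ corresponds to the third face at the tip. The vertex $y$ is a $\mathsf B$, because the face of a $\mathsf U$ is bounded only by chords of its own letter.

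Replace these four edges by $y_1y$, $zy$ and $y_2y$. Doing so for every down-letter gives a spanning tree on the terminals for the band below. Any chord crossing a new edge would have to end at $q$ or $q'$, or cross one of the four old edges. Hence the new edges cross neither the upper tree nor each other.

**Rows $f\pm2$ and $f\pm3$.** Rows $f\pm2$ consist of $\mathsf B$'s. For the bands towards $f\pm3$, use the path through consecutive surviving vertices, which crosses nothing. Rows $f\pm2$ lead, so the dual trees are stars at the right frame. The two stars in a row shared by two stages do not cross.

**Caps.** We now specify the caps, which do not depend on $C$. They contain the chords $rs$ and $rt$ of every wire, and they join the right frame to every vertex other than the wire vertices $u,t$.

The cap $C_0$ contains all chords recorded in row 0. The cap $C_k$ contains all chords recorded in row $k$ once $rt$ is flipped to $us$ in each wire of $C$. Complete the recorded chords in the other rows to triangulations, and apply Lemma 5. ∎

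### 5.4 Soundness

**Lemma 10.** *For suitable constants $\eta,\mu,L$, we have $\operatorname{vc}(G)\le\mathrm{val}-\Lambda+k+\gamma n/2$.*

*Proof.* Fix an optimal solution. Its excesses and cap distances add up to $\mathrm{val}-\Lambda+k$, which is at most $2n$ by Lemma 9. Write $G_j^\downarrow,H_j^\downarrow$ for the graph and tree of Lemma 6 on row $j$ that come from the band below. Write $G_j^\uparrow,H_j^\uparrow$ for those from the band above.

Let $C$ be the set of wires whose tip has degree one in $G_j^\downarrow$ for some $j<k$. We show that $C$ is small and covers almost all edges.

**Step 1: $|C|\le\mathrm{val}-\Lambda+k$.** For a wire in $C$, take the largest such $j$. By Lemma 6(b), the chord $us$ of the wire in row $j+1$ occurs in the separation above that row. If this chord is lost, charge the wire to it. If it is not lost and $j+1=k$, charge the wire to it as a chord of $R_k\setminus C_k$. There are at most $d(C_k,R_k)$ such chords.

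In the remaining case, the tip $t$ in row $j+1$ has only the neighbours $u,s$ in $R_{j+1}$, but has degree at least two in $G_{j+1}^\downarrow$. Suppose that $t$ meets no lost chord of the band below. Then $u$ is Steiner, or a copy of $ts$ is surplus. Charge the wire to that defect.

In a given row, let $E$ be the set of tips still uncharged. Each meets a lost chord of the band below. We claim that every component of the graph of these lost chords has at least as many edges as it has vertices in $E$. This is clear if the component has a vertex outside $E$.

Otherwise, take one of its chords $xy$. When this chord is present, it is a side of a triangle $xzy$ with $z$ between $x$ and $y$ in the row. If $z\notin E$, then neither $xz$ nor $zy$ is lost. Then $z$ is a row-neighbour of two different wire tips, which is impossible. So $z\in E$, all three sides are lost, and the component contains a cycle. This proves the claim.

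Thus all wires of $C$ can be charged to distinct objects. In each band we have used only lost chords, and Steiner vertices and surplus edges of its upper row. Lemma 6(c) gives the bound.

**Step 2: most tips are good.** Fix one of the $J$ matchings. Among its $\mu$ stages, choose one with the fewest defects, counting both rows of all six bands. It has $\Delta\le4n/\mu$ defects. From now on, implied constants are absolute.

Work in the middle row $f$ of this stage. Let $B^*$ be the set of vertices lying in both $H_f^\uparrow$ and $H_f^\downarrow$. It consists of the $\mathsf B$'s and at most $\Delta$ Steiner vertices.

Consider the tips of letters and the tips of wires outside $C$. Each is a terminal for just one band, and we call the corresponding graph and tree its own. A tip is *good* if it is not in $B^*$, and its own tree joins it to two distinct vertices of $B^*$ by chords of $R_f$. We show that all but $O(\Delta)$ of these tips are good. By symmetry we treat the $\mathsf D$ tips.

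Wire tips outside $C$ have degree at least two. Suppose that a letter tip has degree one. By Lemma 6(b), the chord $qq'$ over its triple $q\,z\,q'$ in row $f+1$ occurs. If this chord is not lost, then an edge of $H_{f+1}^\downarrow$ at $z$ is lost, or ends at a Steiner vertex $q$ or $q'$. So only $O(\Delta)$ tips have degree one.

Discard these tips, the tips in $B^*$, and those meeting lost chords or surplus edges. Each remaining tip has at least two tree neighbours, all joined to it in $R_f$.

For each remaining tip that has a tree neighbour outside $B^*$, choose one such chord. The chosen chords are noncrossing, and none has an end in $H_f^\uparrow$. They cut the row polygon into regions, which induce a noncrossing partition of the vertices of $H_f^\uparrow$. Only lost edges of that tree can join different regions, so the partition has at most $\Delta+1$ classes.

A noncrossing partition with $c$ classes has at most $2(c-1)$ cyclically consecutive pairs lying in different classes. (Remove a class that is an interval, and use induction.) The two row-neighbours of a tip with a chosen chord form such a pair. So there are at most $2\Delta$ such tips, and the rest are good.

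Fix two neighbours as in the definition for each good tip.

**Step 3: most bit rungs are aligned.** The set $Z=B^*\cap X$ has size $O(n)$. The good tips with both neighbours in $Z$ number at most $2|Z|$, because their edges lie in two trees. For each $z\in Z$, at most two good tips in $X$ are joined both to $z$ and to $Y$, because two on the same side of $z$ would produce a crossing. Hence $N-O(n)$ bit rungs have a good tip on $X$ with both neighbours in $Y$.

The vertices of $B^*$ divide $Y$ into $N+O(n)$ *gaps*. Each tip just counted spans the interval between its two neighbours. As the chords do not cross, these intervals have disjoint interiors and follow ladder order. All but $O(n)$ of them are therefore single gaps.

All but $O(n)$ gaps are *clean*. By this we mean that the gap runs from the post of a bit rung to the preceding $\mathsf B$, and that the one letter inside has a good tip. Put $\pi(i)=j$ if the tip on $X$ of bit rung $i$ spans exactly the clean gap of bit rung $j$. Then $\pi$ is increasing and is defined at $N-O(n)$ points.

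Suppose that $\pi(i)=j$. The tip inside the gap is enclosed by the two chords from $X$, so its two neighbours are the ends of the gap. If the two tips were of the same kind, their tree would contain a 4-cycle. So they are of opposite kinds, which means $W_i=W_j$.

Choose $L$ so large that the $O(n)$ term is at most $\delta Ln$. Call bit rung $i$ *aligned* if $\pi(i)=i$. By Lemma 8, all but $\eta n$ segments contain an aligned rung.

**Step 4: most edges are covered.** Consider an edge rung whose two segments both contain an aligned rung. Choose one in each, with $g$ bit rungs strictly between them. At each of the two aligned tips on $X$, take the chord to $Y$ that is nearer to the edge rung. These two chords of $R_f$ bound a subpolygon $\Pi$. Different edge rungs give disjoint subpolygons.

The polygon $\Pi$ has $g+5$ vertices labelled $\mathsf B$: there are $g+1$ posts and four wire vertices. Strictly between its two bounding chords it has $g+5$ tips labelled $\mathsf D$. Each bit rung contributes one, and the edge rung contributes three letter tips and two wire tips.

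Suppose that neither wire is in $C$, that all these tips are good, and that $\Pi$ has no Steiner vertex. Then each of the $g+5$ tips is joined in $H_f^\downarrow$ to two of the $g+5$ $\mathsf B$'s. This gives $2(g+5)$ edges on $2(g+5)$ vertices of a tree, which is impossible.

So $C$ misses at most $\eta n+O(\Delta)$ edges of this matching. Summing over the matchings, and adding one end of each missed edge, we obtain
$$\operatorname{vc}(G)\le|C|+J\big(\eta+O(1/\mu)\big)n.$$
Choose $\eta$ and $\mu$ so that the last term is at most $\gamma n/2$. ∎

*Proof of Theorem 1.* By Lemmas 7, 9 and 10, we can compute $T$, $T'$ and $A=(k+1)M+\Lambda$ in polynomial time, with
$$\operatorname{vc}(G)-\gamma n/2-O(1)\ \le\ d(T,T')-A\ \le\ \operatorname{vc}(G)+O(1).$$
Since $k$ and $L$ are constants, $A=O(n)$. The two cases of Proposition 4 therefore give distances that differ by a constant factor greater than 1. ∎

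## 6. Proof of Theorem 2

By (F1) we may cut along common diagonals. So assume that $T$ and $T'$ have $n\ge2$ diagonals each, with none in common. Write $d(T,T')=n+f$.

The union $\sigma=T\cup T'$ is a simple triangulation of the sphere, whose *faces* are the triangles of $T$ and $T'$. Let $t$ be the number of its 3-cycles that are not faces. Call a vertex *plain* if it meets exactly one diagonal of $T$ and exactly one of $T'$. Let $r$ be the number of vertices that are not plain.

**Lemma 11.** *A sequence of at most $2n-t-1$ flips can be found in polynomial time.*

*Proof.* For $t=0$, use (F1). Otherwise take a nonfacial triangle. It has a diagonal of $T$ and a diagonal of $T'$ among its sides. Let $T''$ contain this triangle, agree with $T$ beyond its sides in $T$, and agree with $T'$ beyond its sides in $T'$.

The pairs $(T,T'')$ and $(T'',T')$ reduce to instances without common diagonals. Their spheres are the two pieces of $\sigma$ cut along the triangle. Their parameters satisfy $n_1+n_2=n$, $n_1,n_2\ge1$ and $t_1+t_2=t-1$. Apply induction. ∎

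**Lemma 12.** $r\le8f+7t$.

*Proof.* A shortest sequence uses exactly $f$ *foreign* diagonals, meaning diagonals outside $\sigma$. Each flip involves four triangles. By (F1), each face is involved in one flip, and each other triangle that occurs is involved in two. Form a graph whose nodes are the $n+f$ flips and whose edges are these other triangles. It has $n+2f-1$ edges and no isolated node.

The edge at a node of degree one is a nonfacial 3-cycle of $\sigma$, so there are at most $2t$ such nodes. Since $\sum(\deg-2)=2f-2$, the nodes of degree at least three meet at most $6f+6t-6$ edges.

Discard those edges, and the at most $t$ edges that are 3-cycles of $\sigma$. Also discard the at most $4f$ edges at degree-two flips that insert or remove a foreign diagonal. At least $n+5-8f-7t$ edges remain.

A remaining edge is a triangle $abx$ with $ab$ foreign. Both of its flips have degree two and have $ab$ as a side. Let $y$ and $y'$ be their fourth vertices. Then $axy$ and $bxy$ are faces, one in $T$ and one in $T'$, so $xy$ is a polygon edge. The same holds for $y'$, and $y'\ne y$.

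These four faces surround $x$, so $x$ is plain, with diagonals $xa$ and $xb$. In particular $x$ determines the triangle. So at least $n+5-8f-7t$ of the $n+3$ vertices are plain. ∎

**Lemma 13.** *A sequence of at most $\frac{11}6n+36r$ flips can be found in polynomial time.*

*Proof.* A *core* is a maximal boundary path of plain vertices with $w\ge1$ edges. It is fanned to a vertex $a$ in $T$ and to a different vertex $b$ in $T'$. Deleting the interior vertices of all cores leaves a polygon with $\rho\le3r$ vertices, in which the cores are disjoint edges.

Number its vertices $1,\dots,\rho$ so that $\{1,\rho\}$ is not a core. Classify the cores by the six possible orders of $a$, $b$ and the core. *Select* the class with the largest total $\sum(w-1)$.

**Claim.** In the small polygon we can find a sequence of at most $12\rho$ flips in which each selected edge is a side of exactly one flip, and no flip has two selected sides.

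The claim implies the lemma as follows. Cut off each unselected core by a fan at one of its ends, using $w-1$ flips in $T$ and $w-1$ in $T'$. Then follow the sequence of the claim, keeping each selected core fanned to its current apex. Its one flip becomes $w$ flips. The sum of $w-1$ over all cores is at most $n$, so the total is at most $\frac{11}6n+12\rho$.

We now prove the claim. By reflection and by exchanging $T$ and $T'$, there are two cases for the selected edges $\{x,x+1\}$.

**Case 1: $b<x<x+1<a$.** Add a vertex $o$ between $\rho$ and 1. Let $S_x$ consist of the chords of $T'$ within $[1,x]$ and the chords of $T$ within $[x,\rho]$, completed by a fan at $o$.

To pass from $S_x$ to $S_{x+1}$, remove the chords of $T$ with left end $x$, longest first. Then insert the chords of $T'$ with right end $x+1$, shortest first. The polygon edge $\{x,x+1\}$ is left in place, and each other chord costs one flip.

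At a selected edge, replace these two flips by the three flips
$$ox\to ab,\qquad xa\to b(x+1),\qquad ab\to o(x+1).$$
Only the middle one changes the triangle on the selected edge. Finally, contract the edge $\{o,1\}$. At most $3\rho$ flips are used.

**Case 2: $a<b<x$.** View triangulations as binary trees whose leaves are the edges $\{i,i+1\}$. We simulate Okasaki's catenable lists [Ok] by rotations.

A *unit* is a subtree that is left intact during this procedure. A *list* is an ordered rooted tree whose nodes are units, and whose preorder runs from right to left along the polygon. A list with root $c$ and child lists $G_1,\dots,G_j$ is represented by the binary tree
$$\big((G_j,(G_{j-1},(\dots,G_1))),\ c\big),$$
or by $c$ if $j=0$. There are two operations.

- To *link* sibling lists $(G,G')$, make $G$ the last child of the root of $G'$. This takes at most one rotation.
- To *pop* a list, detach its root. Then link $G_j$ to $G_{j-1}$, the result to $G_{j-2}$, and so on. Each of these links takes at most two rotations. Successively popped roots are collected in a subtree $B$ on the right, at one rotation each.

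Process $T$ from the leaves up, turning each subtree into a list. An unselected leaf is a unit. At a node with no selected leaf as a child, link the two lists.

A selected leaf $e=\{x,x+1\}$ is the right sibling of the subtree on $[a,x]$. Pop that list until $B$ spans $[b,x]$. Then rotate $((G,B),e)$ to $(G,(B,e))$, and declare $(B,e)$ a unit. The result is a list. The popping can stop exactly at $b$, because every unit is bounded by a chord of $T'$, which cannot cross the chord $\{b,x+1\}$. This last rotation is the only one having $e$ as a side, and it gives $e$ its final apex.

There are at most $\rho$ units, hence at most $\rho$ pops. To count the links made during pops, mark the edges that they create. We maintain the following invariant in each list with preorder $v_0,v_1,\dots$:

> The number of marked edges whose parent end is among $v_0,\dots,v_i$ is at most $i+\operatorname{depth}(v_i)$.

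An unmarked link preserves the invariant. By the case $i=0$, a pop destroys no marked edge. During a pop, a node of the $j$th child list has its index decreased by 1, its depth increased by $j-2$, and its count increased by at most $j$. Erasing the first three marks, in preorder of their parent ends, therefore restores the invariant.

At most $\rho$ marks remain at the end, so pops make at most $4\rho$ links. We have used at most $\rho$ rotations at nodes of $T$, at most $\rho$ to collect roots, and at most $8\rho$ for the links in pops. Finish with at most $2\rho$ flips by (F1). These keep the triangles on the selected edges. ∎

*Proof of Theorem 2.* Output the shorter of the sequences from Lemmas 11 and 13. By Lemma 12, its length is at most
$$\tfrac{252}{253}(2n-t)+\tfrac1{253}\big(\tfrac{11}6n+288f+252t\big)=\big(2-\tfrac1{1518}\big)n+\tfrac{288}{253}f\le\big(2-\tfrac1{1518}\big)(n+f).\qquad∎$$

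## 7. Proof of Theorem 3

For an integral 2-cycle $X$ in a simplex, let $\operatorname{Zvol}(X)$ be the least $\ell_1$-norm of an integral 3-chain with boundary $X$. It is subadditive, and coning gives $\operatorname{Zvol}(X)\le\|X\|_1$. Doyle, Ellison and Wang [DEW2] proved that $\operatorname{Zvol}(\sigma)=\operatorname{tetvol}(\sigma)$ for every simplicial 2-sphere $\sigma$. We combine their vertex projections with planar separators.

Let $\sigma$ have $v$ vertices, so that $\operatorname{Zvol}(\sigma)\ge(2v-4)/4$. Fix a small $\theta$ with $1/\theta$ an integer. Put $D_0=1$ and $D_{i+1}=(D_i/\theta)^3$. For some $i<1/\theta$, the vertices with degree in $(D_i,D_{i+1}]$ have total degree at most $6\theta v$. Put them in a set $Z$. Let $S$ be the set of vertices of larger degree, so that $|S|\le6v/D_{i+1}$.

By the planar separator theorem [LT], we can add at most $\theta v/D_i$ vertices of degree at most $D_i$ to $Z$ so that every component of $\sigma-S-Z$ has $O(D_i^2/\theta^2)$ vertices. By planarity, at most $2|S|$ components have three or more neighbours in $S$. Add these components to $Z$ as well. The total degree of $Z$ is now $O(\theta v)$.

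For each remaining component $K$, choose two points $a,b$ that lie in no remaining component and include all neighbours of $K$ in $S$. Use new symbols if necessary. Let $\pi_K$ fix $K\cup\{b\}$ and send every other vertex to $a$. It induces a chain map, and $\sigma_K=\pi_K(\sigma)$ is a cycle of bounded size.

A tetrahedron survives $\pi_K$ only if it has at least three vertices in $K\cup\{b\}$. This cannot happen for two different components. Projecting an optimal filling of $\sigma$ therefore gives
$$\sum_K\operatorname{Zvol}(\sigma_K)\le\operatorname{Zvol}(\sigma).$$

A face of $\sigma$ meets at most one component, and it is killed by $\pi_K$ unless it meets $K$. If it meets $K$ and avoids $Z$, it is fixed by $\pi_K$. At most $2|S|$ faces lie within $S$. Hence $\|\sigma-\sum_K\sigma_K\|_1=O(\theta v)$, and
$$\operatorname{Zvol}(\sigma)\le\sum_K\operatorname{Zvol}(\sigma_K)+O(\theta v).$$

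Each $\operatorname{Zvol}(\sigma_K)$ can be found by exhaustive search on $K\cup\{a,b\}$, in time depending only on $\theta$. Taking $\theta$ small enough in terms of $\varepsilon$ completes the proof. ∎
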